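\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}

\title{Critical Behaviour of the Contact Process on High-Dimensional Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the contact process on a $d$-dimensional torus with $N$ sites, at and near the critical value of the infinite lattice. In populations without geometry, such as the complete graph and the partner model, a critical epidemic is known to last for a time of order $\sqrt N$. We prove that the same is true on the torus whenever $d>4$ and the infrared bound holds. This covers sufficiently spread-out models in every dimension $d>4$, and the nearest-neighbour model in high dimensions. We show that the critical window has width $1/\sqrt N$, that within it the rescaled number of infectious sites converges to a logistic Feller diffusion, and that the extinction time divided by $\sqrt N$ converges, together with all its moments, to the time at which this diffusion hits zero.
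\end{abstract}

\section{Introduction}

In the contact process the sites of a graph are individuals, each of them healthy or infectious. An infectious individual passes the disease to its neighbours at a rate proportional to a parameter $\lambda$, and recovers at rate $1$, after which it can be infected again. On the lattice $\Z^d$ the disease can persist forever exactly when $\lambda$ exceeds a critical value $\lambda_c$ \cite{BG90}. In a finite population it always disappears, and the basic question is how long this takes.

Away from the critical value the answer is known. In a box of $\Z^d$ with $N$ sites, the extinction time is of order $\log N$ if $\lambda<\lambda_c$ and is exponential in $N$ if $\lambda>\lambda_c$; see \cite{DL} and \cite[Section I.3]{Lig}. The same dichotomy holds on random regular graphs \cite{MV}, and in the partner model \cite{FED}, where the disease is transmitted within monogamous partnerships.

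At the critical value, the sharp results concern populations without geometry. On the complete graph the epidemic lasts for a time of order $\sqrt N$ and is described by a diffusion \cite{DSS,DoL}. Foxall \cite{Fox} proved that the order is still $\sqrt N$ in the partner model, and Basak, Durrett and Foxall \cite{BDF} found the diffusion limit there. In these models a few counts form a Markov chain and the critical value is explicit. Neither is true on a lattice, and much less is known. For $d=1$, Durrett, Schonmann and Tanaka \cite{DST} placed the critical extinction time between $N$ and $N^4$. For $d>4$, the lace expansion describes the critical process on the infinite lattice \cite{Sak,HS,HoHo}, and physicists have long predicted that a periodic box behaves like the complete graph \cite{JSS,LJ}. We prove this prediction. The analogous question for percolation, on the order of the largest critical cluster in a high-dimensional torus, was answered by Heydenreich and van der Hofstad \cite{HH}.

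Let $D$ be a probability distribution on $\Z^d\setminus\{0\}$ that is supported in $[-L,L]^d$, is invariant under the symmetries of the lattice, and gives positive mass to the unit vectors. In the \emph{nearest-neighbour} model $D$ is uniform on the $2d$ unit vectors. In the \emph{spread-out} model it is uniform on the non-zero points of $[-L,L]^d$. The state of the process is the set $A$ of infectious sites, and it changes in two ways.
\begin{itemize}
\item Each $x\in A$ is removed from $A$ at rate $1$.
\item Each $x\notin A$ is added to $A$ at rate $\lambda\sum_{y\in A}D(x-y)$.
\end{itemize}
These rules define the process both on $\Z^d$ and on the torus $\T=(\Z/r\Z)^d$ with $r>2L$, which has $N=r^d$ sites. The symbol $\lambda_c$ always denotes the critical value on $\Z^d$.

We say that the \emph{infrared bound} holds if there is $C$ such that the process on $\Z^d$ started from $\{0\}$ satisfies
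\begin{equation}\label{IR}
\Big|\int_0^\infty\sum_{x\in\Z^d}e^{ik\cdot x-i\omega t}\,\P_\lambda(x\text{ is infectious at time }t)\,dt\Big|\le\frac{C}{|k|^2+|\omega|}
\end{equation}
for all $\lambda<\lambda_c$, $k\in[-\pi,\pi]^d$ and $\omega\in\R$. The integral converges absolutely by \cite{BG91}. Sakai \cite{Sak} proved \eqref{IR} for the spread-out model with $d>4$ and $L$ large enough, and for the nearest-neighbour model with $d$ large enough. This is the only input that we take from the lace expansion.

The limit will be the logistic Feller diffusion
\begin{equation}\label{Z}
dZ_t=Z_t(\alpha-Z_t)\,dt+\sqrt{2Z_t}\,dW_t,
\end{equation}
where $W$ is a Brownian motion and $\alpha\in\R$. It is absorbed at $0$, and $\infty$ is an entrance boundary (see \cite{Lam}): as $Z_0\uparrow\infty$, the solutions increase to a process that is finite and continuous for $t>0$. For this process the hitting time $\sigma$ of $0$ is positive, and the scale function and speed measure give
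\begin{equation}\label{meansigma}
\E\sigma=\int_0^\infty\frac1y\int_0^y e^{\alpha(y-z)-(y^2-z^2)/2}\,dz\,dy<\infty .
\end{equation}
For $\alpha=0$ this equals $(\pi/2)^{3/2}$. Let $\xi^\T_t$ be the contact process on $\T$ with every site initially infectious, and let $\tau_N$ be its extinction time. Our main result is as follows.

\begin{theorem}\label{main}
Let $d>4$ and suppose that \eqref{IR} holds. There are constants $\chi,\nu,\beta\in(0,\infty)$, depending only on $D$, with the following property. Let $r\to\infty$, and let the infection rate $\lambda=\lambda_N$ satisfy $\sqrt N(\lambda_N-\lambda_c)\to a\in\R$. Let $Z$ solve \eqref{Z} with $\alpha=a\beta/\nu$ and $Z_0=\infty$. Then
\begin{itemize}
\item the finite-dimensional distributions of $\big(|\xi^\T_{t\sqrt N}|/\sqrt N\big)_{t>0}$ converge to those of $\big(\sqrt\chi\,Z_{\nu t}\big)_{t>0}$,
\item $\tau_N/\sqrt N$ converges in distribution to $\sigma/\nu$, and
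\item there is $C$ such that $\P(\tau_N>mC\sqrt N)\le2^{-m}$ for all integers $m\geq1$, so all moments of $\tau_N/\sqrt N$ converge.
\end{itemize}
In particular, if $\lambda=\lambda_c$ then $\E\tau_N\sim\nu^{-1}(\pi/2)^{3/2}\sqrt N$.
\end{theorem}

By \eqref{meansigma} and monotonicity in $\lambda$, the ratio $\E\tau_N/\sqrt N$ tends to $0$ if $\sqrt N(\lambda_N-\lambda_c)\to-\infty$, and to $\infty$ if $\sqrt N(\lambda_N-\lambda_c)\to\infty$. Thus the critical window contains $\lambda_c$ and has width exactly of order $1/\sqrt N$. The periodic boundary matters: in an ordinary box the critical epidemic is much shorter (Remark \ref{box}).

Here is why one should expect the result. If there are $I$ infectious sites, random fluctuations change $I$ by a constant factor in a time of order $I$. If the sites are well mixed, encounters between unrelated lines of infection remove about $I^2/N$ of them per unit time, which changes $I$ by a constant factor in a time of order $N/I$. The two times agree when $I\approx\sqrt N$. Mixing takes a time of order $r^2$, and this is small compared with $\sqrt N=r^{d/2}$ precisely when $d>4$.

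The difficulty is that the infectious sites are never well mixed locally. They come in clumps, and the growth rate per site has to be known to within $o(1/\sqrt N)$. We deal with this by measuring a set through its expected number of infectious sites at a much later time. This is in the spirit of the anticipated variables of \cite{Fox}, which count a partnership according to its state at breakup. We also avoid computing the effect of an encounter directly. When time is reversed, the merging of two lines of infection becomes a branching, so the quadratic term in the drift can be read from the variance of a single cluster on $\Z^d$.

Section \ref{secprelim} derives the basic bounds from \eqref{IR}. The proof then has three parts.
\begin{itemize}
\item In Section \ref{secvalue} we show that the critical process on $\Z^d$ remembers its initial set $A$, at the level of expectations, only through one number $h(A)$ (Proposition \ref{ratio}). This follows from a Liouville theorem and requires no small parameter. The constants in Theorem \ref{main} are defined in terms of $h$.
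\item In Section \ref{secmix} we compare the torus with $\Z^d$, and show that the infection reaches a local equilibrium in time $o(\sqrt N)$ (Proposition \ref{loceq}).
\item In Section \ref{secext} we find the drift and variance over a time $\delta\sqrt N$ (Proposition \ref{step}). The theorem is then obtained in Propositions \ref{full} and \ref{ext}.
\end{itemize}

\section{Definitions and Preliminaries}\label{secprelim}

From now on the hypotheses of Theorem \ref{main} are in force, and we write $n=\sqrt N$ and $\lambda=\lambda_N$. We use three contact processes: $\eta$ on $\Z^d$ with rate $\lambda_c$, $\tilde\eta$ on $\Z^d$ with rate $\lambda$, and $\xi$ on $\T$ with rate $\lambda$. A superscript gives the initial set, which is always finite, and is omitted when this set is $\{0\}$.

\begin{definition}
For finite sets $A$ and $B$, let
\begin{align*}
u^A_t(x)&=\P(x\in\eta^A_t), & G^{A,B}_t(x)&=\P\big(\eta^A_t\cap(B+x)\ne\emptyset\big),\\
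H_t(A)&=\E|\eta_t^A|, & k^A_t(z)&=\E|\eta^A_t\cap(\eta^A_t+z)|.
\end{align*}
The same quantities for $\tilde\eta$ carry a tilde, and those for $\xi$ carry a bar. For a function $f$ on $\Z^d$, define $\per f(x)=\sum_{v\in\Z^d}f(x+rv)$, a function on $\T$. For $\varphi\ge0$, let $\I_\varphi(A)=\sum_{x,y\in A}\varphi(x-y)$.
\end{definition}

All $\ell^p$ norms are with respect to counting measure. By Cauchy--Schwarz, each of the three processes satisfies
\begin{equation}\label{CS}
\E\,\I_\varphi(\eta^A_t)=\sum_z\varphi(z)k_t^A(z)\le\|\varphi\|_2\,\|k^A_t\|_2 .
\end{equation}
Let $Q_R=[-R,R]^d\cap\Z^d$ and $s_R(z)=\min(1,|z|_1/R)$, and let $\bar s_R$ be the same function defined with the distance on $\T$. A fixed finite subset of $\Z^d$ is also regarded as a subset of $\T$ when $r$ is large. For $A\subseteq\T$ we put $[A]=1+|A|/n$.

\begin{remark}
The processes $\tilde\eta$ and $\xi$ are only considered at times $t\le Kn$, where $K\geq2$ is fixed but arbitrary. Constants $c$ and $C$ may change from line to line. They may depend on $D$, on $K$ and on $\sup_Nn|\lambda_N-\lambda_c|$, and any other dependence is shown by a subscript. We write $\epsilon_R$ for a quantity that tends to $0$ as $R\to\infty$ and does not depend on $N$ or $t$.
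\end{remark}

We use the graphical construction and its standard consequences \cite{Lig}. The process is additive, meaning that $\eta^{A\cup B}_t=\eta^A_t\cup\eta^B_t$. It is self-dual, meaning that $\P(\eta^A_t\cap B\neq\emptyset)=\P(\eta^B_t\cap A\ne\emptyset)$. The function $u_t$ is even, and
\[
u_{s+t}\le u_s*u_t,\qquad u_{s+t}(x+y)\ge u_s(x)u_t(y).
\]
The process is dominated by a branching random walk. Hence on bounded time intervals all moments of $|\eta_t|$ and all exponential moments of $u_t$ are bounded, and the same holds for $\tilde\eta$ uniformly in $N$.

Two couplings will be needed. First, we build $\eta$ and $\tilde\eta$ from the same marks, giving extra arrows to the process with the larger rate. Splitting an infection path at its first extra arrow gives
\begin{equation}\label{duh}
|\tilde u_t-u_t|\le|\lambda-\lambda_c|\int_0^tu_s*D*\tilde u_{t-s}\,ds .
\end{equation}
Second, we lift $\xi$ to $\Z^d$, as is done for covering graphs in \cite{HH,MV}. Suppose the points of $A\subset\Z^d$ are distinct modulo $r$. Let $\zeta^A_t$ follow the marks of $\tilde\eta$, except that an arrow into $y$ is \emph{ignored} if $\zeta^A_{t-}$ contains $y+rv$ for some $v\ne0$. Then $\zeta^A_t\subseteq\tilde\eta^A_t$, its points remain distinct modulo $r$, and its projection to $\T$ is a copy of $\xi^A_t$.

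The first lemma is the only place where \eqref{IR} is used.

\begin{lemma}\label{twopoint}
Let $\psi(t)=(1+t)^{-d/2}+1/N$. Then
\begin{gather*}
1\le\|u_t\|_1\le C,\qquad \|u_t\|_\infty\le C(1+t)^{-d/2},\qquad \per u_t\le C\psi(t),\\
\|\tilde u_t\|_1\le C,\qquad \bar u_t\le\per\tilde u_t\le C\psi(t),\qquad \E|\eta^A_t\triangle\tilde\eta^A_t|\le C|A|t/n .
\end{gather*}
\end{lemma}

\begin{proof}
If $\|u_t\|_1<1$ for some $t$, the same holds at a slightly larger infection rate. By submultiplicativity the process at that rate would die out, which is impossible. So $\|u_t\|_1\ge1$.

For the upper bounds on $u_t$ we may assume $t\ge1$. By Fatou's lemma it is enough to prove them uniformly for rates below $\lambda_c$, so for the moment let $u$ refer to such a rate. Put $F(k,z)=\int_0^\infty\sum_xe^{ik\cdot x-zt}u_t(x)\,dt$. The function $(z+|k|^2)F(k,z)$ is analytic for $\operatorname{Re}z>0$, continuous up to the imaginary axis, and grows at most linearly. On the axis it is bounded by $C$, by \eqref{IR}. The Phragm\'en--Lindel\"of principle gives $|F(k,z)|\le C/|z+|k|^2|$ on the whole half-plane.

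Integrate the inequality $u_t\le u_{t_0}*\dots*u_{t_d}$ over the simplex $t_0+\dots+t_d=t$. The right side becomes the function whose transform is $F^{d+1}$. Inverting along $\operatorname{Re}z=1/t$, with $k$ ranging over $(2\pi/r)\Z^d\cap(-\pi,\pi]^d$, we get
\[
\frac{t^d}{d!}\per u_t(x)\le\frac{C}{r^d}\sum_k\int_\R\frac{d\omega}{(t^{-1}+|k|^2+|\omega|)^{d+1}}
\le\frac{Ct^d}{r^d}\sum_k(1+t|k|^2)^{-d}\le Ct^d\big(r^{-d}+t^{-d/2}\big).
\]
This holds for every $r\ge1$. The choices $r=1$ and $r\to\infty$ give the other two bounds on $u_t$.

The bound on $\|\tilde u_t\|_1$ follows from \eqref{duh} and Gronwall's inequality. Then \eqref{duh} gives $\|\tilde u_t-u_t\|_1\le Ct/n$, and additivity gives the last assertion. Finally, let $\rho(t)=\|\per\tilde u_t\|_\infty/\psi(t)$. Periodize \eqref{duh}, and use the supremum norm for the factor whose time is at least $t/2$. This gives $\rho(t)\le C+(C/n)\int_0^t(1+\rho(s))\,ds$, so $\rho\le C$. The lift shows that $\bar u_t\le\per\tilde u_t$.
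\end{proof}

For a function $F$ of finite sets, let $\nabla_xF(A)=F(A\cup\{x\})-F(A\setminus\{x\})$. Let $q(x,A)$ be the rate at which $x$ changes state in the process under discussion, so that $q(\cdot,A)\le\1_A+C\,D*\1_A$. Put
\[
\Gamma(F,F')(A)=\sum_xq(x,A)\,\nabla_xF(A)\,\nabla_xF'(A),\qquad\Gamma F=\Gamma(F,F).
\]
Write $P_t$ for the semigroup. If $F$ and $F'$ have bounded increments, then $P_{t-s}F(\eta^A_s)$ and $P_{t-s}F'(\eta^A_s)$ are martingales in $s\le t$. Their predictable covariation has density $\Gamma(P_{t-s}F,P_{t-s}F')(\eta^A_s)$. This gives the following estimates.

\begin{lemma}\label{basic}
The following hold for $\eta$, and likewise for $\tilde\eta$ and $\xi$.
\begin{itemize}
\item[(i)] $0\le\nabla_xH_t\le C$, and $\E|\eta^A_t|^p\le C_p|A|(|A|+t)^{p-1}$ for integers $p\ge1$.
\item[(ii)] With differences taken in $A$, we have $\|\nabla_xG^{A,B}_t\|_1\le C|B|$, and $\|\nabla_x\nabla_yG^{A,B}_t\|_1\le k^B_t(x-y)$ for $x\ne y$. In particular $|\nabla_x\nabla_yH_t|\le k_t(x-y)$.
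\item[(iii)] For finite sets $U$ and $U'$,
\[
\sum_x\big|\Cov\big(\1\{\eta^A_t\cap(U+x)\ne\emptyset\},\1\{\eta^A_t\cap(U'+x)\ne\emptyset\}\big)\big|
\le C\sum_{y\in U,\,y'\in U'}\int_0^tH_{t-s}(A)\,(u_s*u_s)(y-y')\,ds .
\]
\end{itemize}
\end{lemma}

\begin{proof}
The bounds on first differences follow from additivity and Lemma \ref{twopoint}. The martingale $M_s=H_{t-s}(\eta^A_s)$ ends at $|\eta^A_t|$ and satisfies $0\le M_s\le C|\eta^A_s|$. Its jumps are bounded and occur at rate at most $C|\eta^A_s|$. For $p\ge2$, Taylor's formula gives
\[
\E M_t^p\le C_p|A|^p+C_p\int_0^t\E|\eta^A_s|^{p-1}\,ds,
\]
and (i) follows by induction.

By additivity, $|\nabla_x\nabla_yG_t^{A,B}(v)|$ is at most the probability that both $\eta^{\{x\}}_t$ and $\eta^{\{y\}}_t$ meet $B+v$. By duality and inclusion--exclusion this equals $\P(x,y\in\eta^{B+v}_t)$. Summing over $v$ gives (ii).

If $F(A)=\1\{A\cap(U+x)\ne\emptyset\}$, then $0\le\nabla_zP_sF\le\sum_{y\in U}u_s(y+x-z)$. Insert this bound, and the same bound for $U'$, in the formula for the covariation. Summing over $x$ and then over $z$ gives (iii).
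\end{proof}

Taking $U$ and $U'$ to be single points in (iii), we find for each of the three processes that
\begin{equation}\label{pair}
k^A_t(z)\le\sum_{x,y\in A}(u_t*u_t)(z+x-y)+C\int_0^tH_{t-s}(A)\,(u_s*u_s)(z)\,ds .
\end{equation}
Next we bound this function in $\ell^2$. Here $d>4$ is essential.

\begin{lemma}\label{norms}
Let $g=\int_0^\infty u_s*u_s\,ds$ and $\bar g_t=\int_0^t\bar u_s*\bar u_s\,ds$.
\begin{itemize}
\item[(i)] $g\in\ell^2(\Z^d)$, so that $\|s_Rg\|_2\le\epsilon_R$. Moreover $k^B_t\le C_Bg$ for all $t$, and
\[
\limsup_{t\to\infty}\|k^A_t\|_2\le C\limsup_{t\to\infty}H_t(A).
\]
\item[(ii)] $\|\tilde k_t\|_2\le\|\per\tilde k_t\|_2\le C$ and $\|\bar g_t\|_2\le C$. If $t\ge r^2$, then $\|\bar k^A_t\|_2\le Cn[A]^2$.
\item[(iii)] For fixed $B$, $\|\bar s_R\bar k^B_t\|_2+\|\bar s_R\bar g_t\|_2\le C_B\big(\epsilon_R+(1+t)/n\big)$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{twopoint}, $\|u_s*u_s\|_2\le C(1+s)^{-d/4}$, which is integrable. Similarly, both $\per(\tilde u_s*\tilde u_s)$ and $\bar u_s*\bar u_s$ have $\ell^2$ norm at most $C(1+s)^{-d/4}+C/n$. With \eqref{pair}, this gives all of (i) and (ii) except the bound $k^B_t\le C_Bg$. That bound follows from \eqref{pair} because $(u_t*u_t)(z+y)\le C_y(u_{t+s}*u_{t+s})(z)$ for $1\le s\le2$.

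For (iii), fix $M$ and look at the terms $\bar u_s*\bar u_s$ that appear in \eqref{pair} and in $\bar g_t$. Those with $s>M$ contribute at most $C_B(M^{1-d/4}+(1+t)/n)$. Those with $s\le M$ have bounded first spatial moments, so they contribute at most $C_BC_M/R$. Now take $M=M(R)\to\infty$ slowly.
\end{proof}

Lastly, we record how second differences control the interaction between distant sites. On $\Z^d$, let $\mathcal P_R$ be the partition into cubes of side $R$ with a uniformly random offset. On $\T$, let it be a uniformly random translate of a fixed product partition into boxes with sides between $R$ and $2R$. Two sites $x,y$ lie in different cells with probability at most $s_R(x-y)$. We write $\operatorname{av}$ for the average over $\mathcal P_R$.

Suppose that $F$ is real or $\ell^1$-valued, that $F(\emptyset)=0$, and that $\|\nabla_x\nabla_yF\|\le\varphi(x-y)$ for $x\neq y$. Adding sites one at a time, we obtain
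\begin{gather}
\operatorname{av}\Big\|F(A)-\sum_{\Lambda\in\mathcal P_R}F(A\cap\Lambda)\Big\|\le\I_{s_R\varphi}(A),\label{cells}\\
\big\|\nabla_xF(A)-\nabla_xF\big(A\cap(x+Q_R)\big)\big\|\le\sum_{y\in A}(s_R\varphi)(x-y).\label{grad}
\end{gather}
On $\T$ these statements hold with $\bar s_R$ in place of $s_R$.

\section{Reproductive Value of a Set}\label{secvalue}

This section concerns only the critical process $\eta$ on $\Z^d$. By a diagonal argument, $t^{-1}\int_0^tH_s(A)\,ds$ converges for every finite $A$ along some sequence of times tending to infinity. Let $h$ be the limit, normalized so that $h(\{0\})=1$. We call $h(A)$ the \emph{reproductive value} of $A$. Functions of this kind were introduced by Swart \cite{Swa} through his eigenmeasures.

The function $h$ is translation invariant, and by Lemmas \ref{basic} and \ref{norms} and additivity,
\begin{equation}\label{hdiff}
0\le\nabla_xh\le1,\qquad|\nabla_x\nabla_yh|\le Cg(x-y)\quad(x\neq y).
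\end{equation}
Dominated convergence gives $P_th=h$, so $h(\eta^A_t)$ is a martingale. Since $H_{s+t}(A)\le CH_s(A)$ for all $s$ and $t$,
\begin{equation}\label{hcomp}
c\,h(A)\le\inf_tH_t(A)\le\limsup_{t\to\infty}H_t(A)\le C\,h(A).
\end{equation}

Our aim is to show that $h$ is the only function of its kind. The reason is that a positive fraction of the infectious sites behave almost as if they were alone. Call $x\in A$ \emph{$\epsilon$-isolated} if $\sum_{y\in A\setminus\{x\}}g(x-y)\le\epsilon$, and let $I_\epsilon(A)$ be the number of such points.

\begin{lemma}\label{isolated}
For each $R$ there are $\kappa_R>0$ and $\varphi_R\geq0$, with $\|\varphi_R\|_2\le\epsilon_R$, such that for all $A$ and all $\epsilon>0$,
\begin{equation}\label{iso}
\E I_\epsilon(\eta^A_1)\ge\kappa_R\big(|A|-\epsilon^{-1}\I_{\varphi_R}(A)\big).
\end{equation}
Consequently, for each $\epsilon>0$ there is $c_\epsilon>0$ such that $\liminf_{t\to\infty}\E I_\epsilon(\eta^A_t)\ge c_\epsilon h(A)$ for all $A$.
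\end{lemma}

\begin{proof}
Fix $x\in A$. Consider the event that during $[0,1]$ no arrow starts or ends in $x+Q_R$, there is no recovery mark at $x$, and there is one at every other site of $x+Q_R$. Let $\kappa_R$ be its probability. On this event $\eta^A_1\cap(x+Q_R)=\{x\}$. Given the event, a site $y\notin x+Q_R$ belongs to $\eta^A_1$ with probability at most $(\1_A*u_1)(y)$.

Put $\varphi_R=u_1*(s_Rg)$. By Markov's inequality, the conditional probability that $x$ is $\epsilon$-isolated in $\eta_1^A$ is at least $1-\epsilon^{-1}\sum_{y\in A}\varphi_R(x-y)$. Summing over $x$ gives \eqref{iso}.

Now apply \eqref{iso} to the set $\eta^A_t$. By \eqref{CS}, Lemma \ref{norms}(i) and \eqref{hcomp}, the lower limit in the statement is at least $\kappa_R(c-\epsilon_R/\epsilon)h(A)$. Choose $R$ large, depending only on $\epsilon$.
\end{proof}

We can now prove the Liouville theorem. Its second step is the classical argument of Choquet and Deny \cite{CD}.

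\begin{lemma}\label{liouville}
Let $\Phi(t,A)$ be a real function of $t\in\R$ and finite $A\subset\Z^d$. Suppose that $\Phi(t,\emptyset)=0$, that $\Phi(t,A)=\E\Phi(t+s,\eta^A_s)$ for all $s\ge0$, and that for some $C_0$,
\[
|\nabla_x\Phi|\le C_0,\qquad|\nabla_x\nabla_y\Phi|\le C_0\,g(x-y)\quad(x\neq y).
\]
Then $\Phi(t,A)=\Phi(0,\{0\})\,h(A)$ for all $t$ and $A$.
\end{lemma}

\begin{proof}
The functions satisfying the hypotheses form a vector space $\mathcal H$. It contains $h$ and is invariant under translations of space and time. We have $|\Phi(t+s,A)-\Phi(t,A)|\le C_0\E|\eta^A_s\triangle A|$, which gives equicontinuity in $t$. Hence the members of $\mathcal H$ with a given $C_0$ form a sequentially compact set for pointwise convergence. Also $|\Phi(t,A)|\le C_0H_s(A)$ for every $s$, so $\Phi/h$ is bounded by \eqref{hcomp}.

\emph{Step 1.} We claim that for every $\Phi\in\mathcal H$,
\begin{equation}\label{maxp}
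M:=\sup_{t,\,A\ne\emptyset}\frac{\Phi(t,A)}{h(A)}=\sup_{t,x}\Phi(t,\{x\}).
\end{equation}
Let $\Psi=Mh-\Phi$, which is non-negative and lies in $\mathcal H$. If the claim fails, there is $b>0$ with $\Psi(t,\{x\})\ge2b$ for all $t$ and $x$. By the bound on second differences, we can choose $\epsilon>0$ so that $\nabla_x\Psi(t,B')\ge b$ whenever $x$ is $\epsilon$-isolated in $B$ and $B'\subseteq B$. Removing the isolated points of $B$ one at a time and using $\Psi\ge0$, we get $\Psi(t,B)\ge bI_\epsilon(B)$. By Lemma \ref{isolated},
\[
\Psi(t,A)=\lim_{s\to\infty}\E\Psi(t+s,\eta^A_s)\ge b\,c_\epsilon h(A)
\]
for all $t$ and $A$. This contradicts the definition of $M$.

\emph{Step 2.} Fix $s\ge0$ and $z\in\Z^d$, and write $\Phi'(t,A)=\Phi(t+s,A+z)-\Phi(t,A)$. Let $M'$ be the number in \eqref{maxp} for $\Phi'$, and choose $(t_j,x_j)$ with $\Phi'(t_j,\{x_j\})\to M'$. Along a subsequence, $\Phi(\cdot+t_j,\cdot+x_j)$ converges to some $\Phi_\infty\in\mathcal H$. The function $M'h-\Phi_\infty'$ is non-negative, lies in $\mathcal H$, and vanishes at $(0,\{0\})$. Since $\P(\eta_t=\{x\})>0$ for all $t>0$ and all $x$, it also vanishes at every $(t,\{x\})$ with $t>0$. Therefore
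\[
\Phi_\infty(1+js,\{jz\})=\Phi_\infty(1,\{0\})+jM'\qquad\text{for all }j\ge1 .
\]
The left side is bounded, so $M'=0$ and $\Phi'\le0$. The same applies to $-\Phi$, so $\Phi'=0$. Thus $\Phi(t,\{x\})$ is constant, and \eqref{maxp} for $\Phi$ and $-\Phi$ finishes the proof.
\end{proof}

This yields the ratio limit theorem on which the rest of the paper is based.

\begin{proposition}\label{ratio}
For all finite $A$ and $B$, $\|G^{A,B}_t-h(A)h(B)u_t\|_1\to0$ as $t\to\infty$.
\end{proposition}

\begin{proof}
Fix $B$. Take any times $t_j\to\infty$ and any functions $f_j:\Z^d\to[-1,1]$, and let
\[
\Phi_j(t,A)=\sum_xf_j(x)\,G^{A,B}_{t_j-t}(x),\qquad t\le t_j .
\]
By Lemma \ref{basic}(ii) and Lemma \ref{norms}(i), these functions satisfy the hypotheses of Lemma \ref{liouville} up to time $t_j$, with a common constant. Every subsequence therefore has a further subsequence that converges to a multiple of $h$. It follows that $\Phi_j(0,A)-h(A)\Phi_j(0,\{0\})\to0$.

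Since the $f_j$ were arbitrary, $\|G^{A,B}_t-h(A)G^{\{0\},B}_t\|_1\to0$. By duality, $G^{\{0\},B}_t(x)=G^{B,\{0\}}_t(-x)$. What we have just proved, applied to the pair $(B,\{0\})$, shows that this is $h(B)u_t(x)$ up to an error that tends to $0$ in $\ell^1$.
\end{proof}

Call $f$ \emph{local} if $f(\emptyset)=0$ and $f(A)$ depends only on $A\cap Q_R$ for some $R$. By inclusion--exclusion, such a function is a finite sum $f(A)=\sum_Bc_B\1\{A\cap B\ne\emptyset\}$. Put $\langle f\rangle=\sum_Bc_Bh(B)$. Proposition \ref{ratio} gives
\begin{equation}\label{local}
\sum_x\big|\E f(\eta_t-x)-\langle f\rangle u_t(x)\big|\to0 .
\end{equation}
We deduce that $p_t=u_t/\|u_t\|_1$ behaves at large times like the law of an aperiodic random walk.

\begin{lemma}\label{semi}
The limit $\chi=\lim_{t\to\infty}\|u_t\|_1\in[1,\infty)$ exists, and $H_t(A)\to\chi h(A)$ for all $A$. As $s,t\to\infty$,
\[
\|p_{s+t}-p_s*p_t\|_1\to0,\qquad\|p_t-p_t(\cdot-z)\|_1\to0\quad\text{for each }z\in\Z^d .
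\]
\end{lemma}

\begin{proof}
Let $f_R(A)=R^{-d}h(A\cap[0,R)^d)$, so that $\sum_xf_R(A-x)=\operatorname{av}\sum_{\Lambda\in\mathcal P_R}h(A\cap\Lambda)$. We have $\E h(\eta_s)=1$, and $\E\,\I_{s_Rg}(\eta_s)\le\epsilon_R$ by \eqref{CS}. Hence \eqref{cells} and \eqref{local} give
\[
\limsup_{s\to\infty}\big|\langle f_R\rangle\|u_s\|_1-1\big|\le\epsilon_R .
\]
So $\chi$ exists and $\langle f_R\rangle\to1/\chi$. Proposition \ref{ratio} with $B=\{0\}$ now gives $H_t(A)\to\chi h(A)$, and with $A=\{z\}$ it gives the last assertion.

Next apply \eqref{cells} to $A\mapsto u^A_t$. Up to translation there are finitely many possible sets $A\cap\Lambda$, so Proposition \ref{ratio} applies to them uniformly. Thus, as $t\to\infty$ with $R$ fixed,
\[
\Big\|u^A_t-\sum_xf_R(A-x)\,u_t(\cdot-x)\Big\|_1\le C\,\I_{s_Rg}(A)+o(1)|A|
\]
uniformly in $A$. Put $A=\eta_s$, take expectations, and use \eqref{local}. We get
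\[
\limsup_{s,t\to\infty}\|u_{s+t}-\langle f_R\rangle\,u_s*u_t\|_1\le\epsilon_R,
\]
and it remains to let $R\to\infty$.
\end{proof}

We now define the remaining constants. Let
\[
J(A)=\sum_{x\notin A}(D*\1_A)(x)\,\nabla_xh(A).
\]
Since $h(\eta_t^A)$ is a martingale, $\lambda_cJ(A)=\sum_{x\in A}\nabla_xh(A)$, and the generator of $\tilde\eta$ sends $h$ to $(\lambda-\lambda_c)J$. For $R\ge L$, define the local function $\gamma_R(A)=q(0,A)\big(\nabla_0h(A\cap Q_R)\big)^2$, where $q$ is the rate for $\eta$. By \eqref{grad} and \eqref{hdiff},
\begin{equation}\label{Gloc}
\Big|\Gamma h(A)-\sum_x\gamma_R(A-x)\Big|\le\I_\varphi(A),\qquad\text{where }\varphi=C\big(s_Rg+D*(s_Rg)\big)\text{ and }\|\varphi\|_2\le\epsilon_R .
\end{equation}
The same bound holds for $J$, with the local function $\1\{0\notin A\}(D*\1_A)(0)\nabla_0h(A\cap Q_R)$ in place of $\gamma_R$.

\begin{lemma}\label{consts}
The limits $w=\lim_{R\to\infty}\langle\gamma_R\rangle$ and $\beta=\lim_{t\to\infty}\E J(\eta_t)$ exist and lie in $(0,\infty)$, and $\E\,\Gamma h(\eta_t)\to\chi w$.
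\end{lemma}

\begin{proof}
Both $\E\,\Gamma h(\eta_t)$ and $\E J(\eta_t)$ are bounded. By \eqref{Gloc}, \eqref{CS} and \eqref{local},
\[
\limsup_{t\to\infty}|\E\,\Gamma h(\eta_t)-\chi\langle\gamma_R\rangle|\le\epsilon_R .
\]
So the limits in $t$ and in $R$ both exist and agree. The same argument applies to $J$. By \eqref{hdiff} there is $\epsilon_0>0$ such that $\nabla_xh(A)\ge1/2$ whenever $x$ is $\epsilon_0$-isolated in $A$. Therefore
\begin{equation}\label{GI}
\Gamma h\ge I_{\epsilon_0}/4\qquad\text{and}\qquad\lambda_cJ\ge I_{\epsilon_0}/2,
\end{equation}
and both limits are positive by Lemma \ref{isolated}.
\end{proof}

The constants in Theorem \ref{main} are $\chi$, $\beta$ and $\nu=\chi^{3/2}w/2$.

Two more estimates on $\eta$ are needed. Lemma \ref{twopoint} says that the infection spreads at least diffusively. The first estimate says that it does not spread much faster.

\begin{lemma}\label{spread}
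For each $\epsilon>0$ there is $C_\epsilon$ such that $\sum_xe^{\theta x_1}p_t(x)\le\exp\big(C_\epsilon(1+t)^{1+\epsilon}\theta^2\big)$ for all $t\geq0$ and $|\theta|\le1$.
\end{lemma}

\begin{proof}
Call the sum $m_t(\theta)$. By symmetry it equals $\sum_x\cosh(\theta x_1)p_t(x)$, so $(m_t(\theta)-1)/\theta^2$ increases with $|\theta|$. Choose $C_0\ge e$ with $p_{2t}\le C_0\,p_t*p_t$ for all $t$. Fix $b\in(0,1)$, and put $M=(\log C_0)/b$ and $\kappa=(e^{(2+b)b}-1)/b\ge2+b$.

Suppose that $m_t(\theta)\le e^{v\theta^2}$ for $|\theta|\le1$, where $v\ge4M$. We claim that $m_{2t}(\theta)\le e^{\kappa v\theta^2}$ for $|\theta|\le1$, provided $t\ge t_0(b)$. There are three cases.
\begin{itemize}
\item If $v\theta^2\ge M$, then $m_{2t}(\theta)\le C_0e^{2v\theta^2}\le e^{(2+b)v\theta^2}$.
\item If $b\le v\theta^2\le M$, then $|2\theta|\le1$, and Cauchy--Schwarz gives
\[
|m_{2t}(\theta)-m_t(\theta)^2|^2\le\|p_{2t}-p_t*p_t\|_1\,(C_0+1)\,m_t(2\theta)^2\le(C_0+1)e^{8M}\|p_{2t}-p_t*p_t\|_1 .
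\]
By Lemma \ref{semi} this is at most $b^4$ for $t\ge t_0(b)$. Then $m_{2t}(\theta)\le e^{2v\theta^2}+b^2\le e^{(2+b)v\theta^2}$.
\item If $v\theta^2\le b$, comparison with the value of $\theta$ at which $v\theta^2=b$ gives $m_{2t}(\theta)-1\le\kappa v\theta^2$.
\end{itemize}
This proves the claim. For $t\le2t_0$ the supposition holds with a single $v$, by comparison with a branching random walk. Repeated doubling shows that it holds at time $t$ with $v=C_b(1+t)^{\log_2\kappa}$. Finally, $\kappa\to2$ as $b\to0$.
\end{proof}

The second estimate bounds the survival probability. For the spread-out model it is known, with exact asymptotics \cite{HoHo}. As there, we use a recursion of the type introduced by Kozma and Nachmias \cite{KN}.

\begin{lemma}\label{surv}
$\P(\eta_t\ne\emptyset)\le C/t$ for all $t>0$.
\end{lemma}

\begin{proof}
Let $m\ge1$, and write $h_s=h(\eta_s)$. The process $m(1-e^{-h_s/m})$ is non-negative and starts below $1$. Its drift is at most $-(2m)^{-1}e^{-(h_s+1)/m}\Gamma h(\eta_s)$. Hence
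\begin{equation}\label{occ}
\int_0^\infty\E\big[\Gamma h(\eta_s);\,h_s\le2m\big]\,ds\le Cm .
\end{equation}
Fix $R$ so that $\epsilon_0^{-1}\E\,\I_{\varphi_R}(\eta_s)\le1/10$ for all $s$. By \eqref{iso}, the Markov property and \eqref{GI},
\begin{align*}
\E\big[|\eta_s|;\,h_s\le m\big]&\le\tfrac1{10}+C\,\E\big[I_{\epsilon_0}(\eta_{s+1});\,h_s\le m\big]\\
&\le\tfrac1{10}+C\,\E\big[\Gamma h(\eta_{s+1});\,h_{s+1}\le2m\big]+\frac Cm\,\E\big[|\eta_{s+1}|\,|h_{s+1}-h_s|\big].
\end{align*}
The last expectation is at most $C\sqrt{2+s}$, because $\E|\eta_{s+1}|^2\le C(2+s)$ and $\E(h_{s+1}-h_s)^2\le C$.

Take $m=ct$ with $c$ small and $t$ large. By \eqref{occ} there is $s\in[t,2t]$ with $\E[|\eta_s|;h_s\le m]\le1/6$. Also $\P(h_s>m)\le1/m$. By additivity,
\[
\P(\eta_{3t}\ne\emptyset)\le\frac1{ct}+\frac16\,\P(\eta_t\ne\emptyset).
\]
So $f(t)=t\,\P(\eta_t\ne\emptyset)$ satisfies $f(3t)\le3/c+f(t)/2$ for large $t$, and is therefore bounded.
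\end{proof}

\section{Mixing on the Torus}\label{secmix}

We first show that over a time $\delta n$, a single cluster feels the torus only through an error of order $\delta^2$. Here and below, $o(\cdot)$ refers to the limit $N\to\infty$.

\begin{lemma}\label{wrap}
Fix finite sets $A,B\subset\Z^d$ and a point $y\in\Z^d$. Uniformly in $t\le Kn$,
\begin{align}
\sum_{v\ne0}\tilde k^A_t(y+rv)&\le C_A\,t/N+o(1/n),\label{wrap1}\\
\E|\tilde\eta^A_t\setminus\zeta^A_t|&\le C_A\,t^2/N+o(1),\label{wrap2}\\
\|\bar G^{A,B}_t-\per G^{A,B}_t\|_1&\le C_{A,B}\,t/n+o(1).\label{wrap3}
\end{align}
\end{lemma}

\begin{proof}
Let $t_0=r^{9/5}$ and $\theta=r^{-19/20}$. By Lemma \ref{spread}, $\sum_xe^{\theta x_1}u_s(x)\le C$ for $s\le t_0$. By \eqref{duh} and Gronwall's inequality the same holds for $\tilde u_s$. For fixed $z$, large $r$ and $v\neq0$, some coordinate of $z+rv$ is at least $r/2$ in absolute value. Using symmetry for $s\le t_0$ and Lemma \ref{twopoint} for $s>t_0$, we obtain
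\[
\sum_{v\ne0}(\tilde u_s*\tilde u_s)(z+rv)\le
\begin{cases}Ce^{-\theta r/2}&\text{if }s\le t_0,\\ Cs^{-d/2}+C/N&\text{if }s>t_0.\end{cases}
\]
Since $d\ge5$, we have $t_0^{1-d/2}=r^{-9(d-2)/10}=o(r^{-d/2})$. So \eqref{wrap1} follows from \eqref{pair}.

An infection path leading to a point of $\tilde\eta^A_t\setminus\zeta^A_t$ must leave $\zeta^A$ through an ignored arrow. At time $s$, ignored arrows out of $\zeta^A$ occur at expected rate at most $\lambda\sum_yD(y)\sum_{v\ne0}\tilde k^A_s(y+rv)$. The endpoint of each has on average at most $C$ descendants at time $t$. Integrating \eqref{wrap1} gives \eqref{wrap2}.

For finite $U\subset\Z^d$ and $x\in\T$, let $m_U(x)$ be the number of $v$ such that $U$ meets $B+x+rv$. Then $\per G^{A,B}_t=\E\,m_{\eta^A_t}$ and $\bar G^{A,B}_t=\E\min(1,m_{\zeta^A_t})$. Moreover,
\[
\|m_U-m_{U'}\|_1\le|B|\,|U\triangle U'|,\qquad
\|m_U-\min(1,m_U)\|_1\le\sum_{y,y'\in B}\sum_{v\ne0}|U\cap(U+y-y'+rv)| .
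\]
Take $U=\zeta^A_t\subseteq\tilde\eta^A_t$ and $U'=\eta^A_t$. Then \eqref{wrap3} follows from \eqref{wrap1}, \eqref{wrap2} and the last bound of Lemma \ref{twopoint}.
\end{proof}

Next we show that the descendants of a small set spread evenly over the torus. No local limit theorem is needed for this.

\begin{lemma}\label{mix}
There are times $S=S_N$, with $S\ge r^2$ and $S=o(n)$, such that for all finite $A,B\subset\Z^d$,
\[
\big\|\bar G^{A,B}_S-\chi h(A)h(B)/N\big\|_1\to0 .
\]
\end{lemma}

\begin{proof}
Let $\mu=\per p_{r^2}$, a probability distribution on $\T$, and let $\hat\mu$ be its Fourier transform. By Lemma \ref{twopoint}, $\mu\le C_0/N$ for a constant $C_0$. By Parseval's identity, $\sum_k|\hat\mu(k)|^2\le C_0$. Fix an integer $M>2C_0$. We claim that for large $N$,
\begin{equation}\label{gap}
|\hat\mu(k)|^2\le1-1/(2M^2)\qquad\text{for all }k\ne0 .
\end{equation}
Suppose this fails for some $k\neq0$. If $X$ and $X'$ are independent with law $\mu$, then $1-|\hat\mu(k)|^2=\E[1-\cos k\cdot(X-X')]$. Since $1-\cos j\theta\le j^2(1-\cos\theta)$, we get $|\hat\mu(jk)|^2\ge1/2$ for $j=1,\dots,M$. These $M$ frequencies cannot all be distinct, so $k$ has order less than $M$. Hence, for some coordinate $l$, the number $e^{ik_l}$ is a non-trivial root of unity of order less than $M$, and $|1-e^{ik_l}|\ge1/M$. With $e_l$ the corresponding unit vector, this gives
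\[
|\hat\mu(k)|\le M\,\|p_{r^2}-p_{r^2}(\cdot-e_l)\|_1 .
\]
The right side tends to $0$ by Lemma \ref{semi}, which is a contradiction for large $N$. This proves \eqref{gap}.

It follows that
\[
\|\mu^{*j}-1/N\|_1^2\le\sum_{k\ne0}|\hat\mu(k)|^{2j}\le C_0\big(1-1/(2M^2)\big)^{j-1}.
\]
For fixed $j$ we have $jr^2=o(n)$. So \eqref{wrap3}, Proposition \ref{ratio} and Lemma \ref{semi} give
\[
\|\bar G^{A,B}_{jr^2}-\chi h(A)h(B)\mu^{*j}\|_1\to0 .
\]
There are countably many pairs $(A,B)$, so we may take $S=j_Nr^2$ with $j_N\to\infty$ slowly enough.
\end{proof}

For the rest of the paper, $T=2S$. After this time, the local statistics of $\xi$ are determined by its density.

\begin{proposition}\label{loceq}
Fix a finite set $B\subset\Z^d$. Uniformly in $A\subseteq\T$ and $T\le t\le Kn$,
\[
\big\|\bar G^{A,B}_t-h(B)\bar H_t(A)/N\big\|_1=o(n)[A]^2 .
\]
Consequently $\sum_{x\in\T}\E f(\xi^A_t-x)=\langle f\rangle\bar H_t(A)+o(n)[A]^2$ for each local function $f$.
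\end{proposition}

\begin{proof}
Fix $R$. For $U\subseteq\T$ put $h_R(U)=\operatorname{av}\sum_{\Lambda\in\mathcal P_R}h(U\cap\Lambda)$, where each cell is identified with a box of $\Z^d$. Apply \eqref{cells} to $U\mapsto\bar G^{U,B}_S$, and Lemma \ref{mix} to the finitely many possible shapes of $U\cap\Lambda$. Uniformly in $U$, this gives
\[
\big\|\bar G^{U,B}_S-\chi h_R(U)h(B)/N\big\|_1\le\I_{\bar s_R\bar k^B_S}(U)+o(1)|U| .
\]
Put $U=\xi^A_{t-S}$ and take expectations. Since $t-S\ge r^2$ and $S=o(n)$, we obtain from \eqref{CS} and Lemma \ref{norms}(ii),(iii) that
\[
\big\|\bar G^{A,B}_t-\chi\,\E h_R(\xi^A_{t-S})\,h(B)/N\big\|_1\le C_B(\epsilon_R+o(1))\,n[A]^2 .
\]
The case $B=\{0\}$ shows that $\chi\,\E h_R(\xi^A_{t-S})$ equals $\bar H_t(A)$ up to an error of the same form. Let $N\to\infty$ and then $R\to\infty$.
\end{proof}

We also transfer Lemma \ref{surv} to the torus.

\begin{lemma}\label{survT}
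For $0<t\le Kn$, we have $\P(\xi_t\ne\emptyset)\le C/t$ and $\E|\xi^\T_t|\le CN/t$.
\end{lemma}

\begin{proof}
The two bounds are equivalent by duality. By the lift, it is enough to bound $f(t)=t\,\P(\tilde\eta_t\ne\emptyset)$, and we may assume $\lambda>\lambda_c$. Suppose that $\tilde\eta_t\ne\emptyset$ but $\eta_{t/2}=\emptyset$. Then some extra arrow leaves $\eta$ before time $t/2$, and its endpoint has descendants for a further time $t/2$. The expected number of extra arrows leaving $\eta$ by time $t/2$ is at most $Ct/n$. With Lemma \ref{surv}, this gives $f(t)\le C+C(t/n)f(t/2)$. Hence $f$ is bounded on $[0,cn]$, uniformly in $N$, for a small $c>0$. Larger $t$ follow by monotonicity.
\end{proof}

\section{Extinction Time}\label{secext}

We follow the epidemic through the quantity
\[
Y(A)=\bar H_T(A)/n,\qquad A\subseteq\T,
\]
which is the rescaled number of infectious sites expected a time $T$ later. Note that $Y(A)\le C[A]$ and $\E Y(\xi^A_t)=\bar H_{T+t}(A)/n$. The next lemma expresses this mean in terms of one cluster on $\Z^d$, run backwards in time.

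\begin{lemma}\label{dual}
Let $y=Y(A)$. Uniformly in $A\subseteq\T$ and $t\le n$,
\[
\Big|\E Y(\xi^A_t)-n\,\E\big[1-e^{-yh(\tilde\eta_t)/n}\big]\Big|\le\big(Ct^2/N+o(1)\big)[A]^2 .
\]
\end{lemma}

\begin{proof}
For finite $B\subset\Z^d$, let $F(B)=\sum_{x\in\T}\P(\xi^A_T\text{ meets the projection of }B+x)$. By the Markov property, duality and the lift, $\bar H_{T+t}(A)=\E F(\zeta_t)$. Adding a point to $B$ increases $F(B)$ by at most $\bar H_T(A)=ny$. So \eqref{wrap2} gives
\[
|\E F(\zeta_t)-\E F(\tilde\eta_t)|\le ny\big(Ct^2/N+o(1)\big).
\]
It remains to show that
\begin{equation}\label{poisson}
\E\Big|F(\tilde\eta_t)-N\big(1-e^{-yh(\tilde\eta_t)/n}\big)\Big|=o(n)[A]^2 .
\end{equation}

Fix $R$. Let $B_1,\dots,B_l$ be the non-empty intersections of $B$ with the cells of the partition $\mathcal P_R$ of $\Z^d$, and let $\pi_i(x)=\bar G_T^{A,B_i}(x)$. We pass from $F(B)$ to $N(1-e^{-yh(B)/n})$ in three steps. In each step we average the error over $\mathcal P_R$ and over $B=\tilde\eta_t$.

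First we treat the cells as independent. Separate them one at a time, applying Lemma \ref{basic}(iii) to the projections of $B_i$ and $\bigcup_{j>i}B_j$. This gives
\[
\operatorname{av}\Big|F(B)-\sum_{x\in\T}\Big(1-\prod_i(1-\pi_i(x))\Big)\Big|\le C|A|\sum_{z,z'\in B}s_R(z-z')\,\bar g_T(z-z').
\]
For large $r$ we have $s_R(z)\le\bar s_R(z)+\sum_{v\ne0}\1\{z\in Q_R+rv\}$. So the mean of the right side is at most
\[
C|A|\Big(\|\per\tilde k_t\|_2\,\|\bar s_R\bar g_T\|_2+\|\bar g_T\|_\infty\sum_{z\in Q_R}\sum_{v\ne0}\tilde k_t(z+rv)\Big)\le(\epsilon_R+o(1))|A|,
\]
by Lemma \ref{norms} and \eqref{wrap1}.

Second, we replace each factor $1-\pi_i(x)$ by $e^{-b_i}$, where $b_i=yh(B_i)/n=h(B_i)\bar H_T(A)/N$. The error is at most $\sum_i(\|\pi_i-b_i\|_1+Nb_i^2)$. The sets $B_i$ have finitely many possible shapes, so by Proposition \ref{loceq} this is at most $|B|\,(o(n)[A]^2+C_Ry^2)$. Its mean is $o(n)[A]^2$.

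Third, we replace $\sum_ih(B_i)$ by $h(B)$ in the exponent. By \eqref{cells} and \eqref{hdiff}, the averaged error is at most $Cny\,\I_{s_Rg}(B)$. Its mean is at most $\epsilon_Rny$, by \eqref{CS} and Lemma \ref{norms}.

Letting $N\to\infty$ and then $R\to\infty$ proves \eqref{poisson}.
\end{proof}

We can now compute the drift and variance. Put
\[
b(y)=a\beta y-\tfrac12\chi w\,y^2 .
\]

\begin{proposition}\label{step}
There is a function $e(\delta)$, tending to $0$ as $\delta\to0$, with the following property. Fix $\delta\in(0,1]$. Uniformly in $t\le\delta n$ and $A\subseteq\T$, and with $y=Y(A)$, each of
\[
\Big|\E Y(\xi^A_t)-y-\frac tn\,b(y)\Big|,\qquad\Big|\Var Y(\xi^A_t)-\frac tn\,\chi^2wy\Big|,\qquad\E\big(Y(\xi^A_t)-\E Y(\xi^A_t)\big)^4
\]
is at most $(\delta e(\delta)+o(1))[A]^3$.
\end{proposition}

\begin{proof}
We allow $e$ to change from line to line. Note that $\inf_R(\epsilon_R+C_R\delta)\to0$ as $\delta\to0$.

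\emph{The mean.} For a local function $f$, the sum $\sum_xf(B-x)$ changes by at most $C_f$ when one point is added to $B$. Also $\E|\eta_s\triangle\tilde\eta_s|\le C\delta$ for $s\le\delta n$. By \eqref{Gloc}, \eqref{CS} and Lemma \ref{norms}, it follows that
\[
|\E\,\Gamma h(\tilde\eta_s)-\E\,\Gamma h(\eta_s)|+|\E J(\tilde\eta_s)-\E J(\eta_s)|\le\epsilon_R+C_R\delta
\]
for every $R\geq L$. Here $\Gamma$ uses the rate $\lambda_c$; using $\lambda$ instead changes the expectation by $O(1/n)$.

The generator of $\tilde\eta$ sends $h$ to $(\lambda-\lambda_c)J$. It sends $h^2$ to $\Gamma h+2(\lambda-\lambda_c)hJ$, with $\Gamma$ now at rate $\lambda$. Both $h(B)$ and $J(B)$ are at most $|B|$. So Lemma \ref{consts} and Lemma \ref{basic}(i) give
\begin{align*}
\E h(\tilde\eta_t)&=1+a\beta\,t/n+O(\delta e(\delta))+o(1),\\
n^{-1}\E h(\tilde\eta_t)^2&=\chi w\,t/n+O(\delta e(\delta))+o(1),\\
n^{-2}\E h(\tilde\eta_t)^3&\le C\delta^2+o(1).
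\end{align*}
The first estimate now follows from Lemma \ref{dual} and the inequality $|1-e^{-z}-z+z^2/2|\le z^3/6$ for $z\ge0$. It implies in particular that
\begin{equation}\label{flat}
|\bar H_s(A)/n-y|\le(C\delta+o(1))[A]^3\qquad\text{for }T\le s\le\delta n .
\end{equation}

\emph{The variance.} The martingale $M_s=\bar H_{T+t-s}(\xi^A_s)$ satisfies $M_t=nY(\xi^A_t)$. Therefore
\begin{equation}\label{varint}
N\Var Y(\xi^A_t)=\int_0^t\E\,\Gamma\bar H_{T+t-s}(\xi^A_s)\,ds .
\end{equation}
The times $s\le T$ contribute at most $CT|A|=o(N)[A]$. So let $T\le s\le t$, and put $s'=T+t-s\in[T,\delta n]$.

For $B\subseteq Q_R$, \eqref{wrap3} and Lemma \ref{semi} give $|\bar H_{s'}(B)-\chi h(B)|\le C_R\delta+o(1)$. Combine this with \eqref{grad} for $\bar H_{s'}$. For every $U\subseteq\T$ we obtain
\[
\Big|\Gamma\bar H_{s'}(U)-\chi^2\sum_{x\in\T}\gamma_R(U-x)\Big|\le(C_R\delta+o(1))|U|+\I_\varphi(U),
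\]
where $\varphi=C\big(\bar s_R\bar k_{s'}+D*(\bar s_R\bar k_{s'})\big)$. By Lemma \ref{norms}(iii), $\|\varphi\|_2\le\epsilon_R+C\delta+o(1)$.

Now take $U=\xi^A_s$. We bound $\E\,\I_\varphi(U)$ using \eqref{CS} and Lemma \ref{norms}(ii), and we evaluate the mean of the sum using Proposition \ref{loceq} and \eqref{flat}. Since $\langle\gamma_R\rangle\to w$, the result is
\[
\big|\E\,\Gamma\bar H_{s'}(\xi^A_s)-\chi^2w\,ny\big|\le(\epsilon_R+C_R\delta+o(1))\,n[A]^3 .
\]
Insert this in \eqref{varint} and choose $R=R(\delta)$ to get the second estimate.

\emph{The fourth moment.} The martingale $M$ has bounded jumps, and its predictable quadratic variation satisfies $\langle M\rangle_t\le C\int_0^t|\xi^A_s|\,ds$. The Burkholder--Rosenthal inequality and Lemma \ref{basic}(i) give
\[
\E(M_t-M_0)^4\le C\big(\E\langle M\rangle_t^2+1\big)\le C\big(t^2(|A|+t)^2+1\big).
\]
Dividing by $n^4$ gives the third estimate.
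\end{proof}

Let $X$ be the diffusion
\[
dX_t=b(X_t)\,dt+\chi\sqrt{wX_t}\,dW_t,
\]
and write $\E_y$ for its expectation when $X_0=y\in[0,\infty]$. With $\nu=\chi^{3/2}w/2$ and $\alpha=a\beta/\nu$, it has the same law as $\sqrt\chi\,Z_{\nu t}$. We first prove convergence when there are $O(n)$ infectious sites at the start.

\begin{proposition}\label{finite}
Suppose that $|A_N|=O(n)$ and $Y(A_N)\to y$. Then the finite-dimensional distributions of $(|\xi^{A_N}_{nt}|/n)_{t>0}$ converge to those of $X$ started from $y$.
\end{proposition}

\begin{proof}
Fix $0<t_1<\dots<t_l$. Choose $\delta_N\to0$ so slowly that, for $t\le\delta_Nn$, the three quantities in Proposition \ref{step} are $o(\delta_N)[A]^3$. For large $N$, take a deterministic grid $0=s_0<s_1<\cdots$ with gaps in $[\delta_N/2,\delta_N]$ that contains the points $t_i-T/n$. Define
\[
X^N_s=Y(\xi^{A_N}_{ns_j})\qquad\text{for }s_j\le s<s_{j+1}.
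\]
Let $B^N$ and $V^N$ be the running sums of the conditional means and the conditional variances of the jumps of $X^N$. In each case the conditioning is on the history of $\xi$ up to the previous grid point.

By \cite[Chapter 7, Theorem 4.1]{EK}, $X^N$ converges in law to $X$ provided that $X^N_0\to y$, the martingale problem for $X$ is well posed, and on every bounded time interval
\begin{itemize}
\item $B^N_s-\int_0^sb(X^N_v)\,dv$ and $V^N_s-\int_0^s\chi^2wX^N_v\,dv$ tend to $0$ uniformly in probability, and
\item the largest jumps of $X^N$, $B^N$ and $V^N$ tend to $0$ in $L^2$.
\end{itemize}
The martingale problem is well posed by the Yamada--Watanabe criterion, with the coefficients extended by $0$ to negative values.

By Lemma \ref{basic}(i), all moments of $[\xi^{A_N}_{ns}]$ are bounded for bounded $s$. A bounded interval contains $O(1/\delta_N)$ grid points. Summing the first two estimates of Proposition \ref{step} therefore gives the first condition. Each jump of $B^N$ or $V^N$ has second moment $O(\delta_N^2)$, and each jump of $X^N-B^N$ has fourth moment $o(\delta_N)$. Summing these bounds gives the second condition. So $X^N$ converges to the continuous process $X$.

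Finally, $X^N_{t_i-T/n}$ is the conditional mean of $|\xi^{A_N}_{nt_i}|/n$ given the state $U$ at time $nt_i-T$. By the martingale formula used in \eqref{varint}, the conditional variance is at most $CT|U|/N$. This has mean $O(T/n)\to0$, which completes the proof.
\end{proof}

Monotonicity now lets us start from the whole torus. This gives the first assertion of Theorem \ref{main}.

\begin{proposition}\label{full}
The finite-dimensional distributions of $(|\xi^\T_{nt}|/n)_{t>0}$ converge to those of $X$ started from $\infty$.
\end{proposition}

\begin{proof}
Fix $0<t_1<\dots<t_l$. The vectors $\mathbf x_N=(|\xi^\T_{nt_i}|/n)_{i\le l}$ are tight by Lemma \ref{survT}. It is therefore enough to show that $\E f(\mathbf x_N)\to\E_\infty f(X_{t_1},\dots,X_{t_l})$ for every bounded continuous $f$ that is increasing in each coordinate.

For the lower bound, fix $y>0$. Let $A$ be a uniformly random subset of $\T$ with $m=\lceil yn/\chi\rceil$ points. By duality and inclusion--exclusion,
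\[
m\,\E|\xi_T|-\frac{m^2}N\,\E|\xi_T|^2\le\E\bar H_T(A)\le\max_{|A'|=m}\bar H_T(A')\le m\,\E|\xi_T| .
\]
We have $\E|\xi_T|\to\chi$ by \eqref{wrap3} and Lemma \ref{semi}, and $\E|\xi_T|^2\le C(1+T)=o(n)$. So there are sets $A_N$ with $m$ points and $Y(A_N)\to y$. By monotonicity and Proposition \ref{finite},
\[
\liminf_{N\to\infty}\E f(\mathbf x_N)\ge\E_yf(X_{t_1},\dots,X_{t_l}).
\]
Now let $y\to\infty$.

For the upper bound, fix $\epsilon\in(0,t_1)$ and $M<\infty$. Any sequence of sets with $|A_N|\le Mn$ has a subsequence along which $Y(A_N)$ converges. So Proposition \ref{finite} gives
\[
\limsup_{N\to\infty}\max_{|A|\le Mn}\E f\big((|\xi^A_{n(t_i-\epsilon)}|/n)_{i\le l}\big)\le\E_\infty f(X_{t_1-\epsilon},\dots,X_{t_l-\epsilon}).
\]
By Lemma \ref{survT}, $\P(|\xi^\T_{\epsilon n}|>Mn)\le C/(\epsilon M)$. Apply the Markov property at time $\epsilon n$, and let $M\to\infty$ and then $\epsilon\to0$.
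\end{proof}

It remains to check that an epidemic with $o(n)$ infectious sites does not linger. This gives the other two assertions of Theorem \ref{main}.

\begin{proposition}\label{ext}
$\tau_N/n$ converges in distribution to $\sigma/\nu$, and there is $C$ such that $\P(\tau_N>mCn)\le2^{-m}$ for all $m\geq1$.
\end{proposition}

\begin{proof}
Start $X$ from $\infty$, so that it hits $0$ at time $\sigma/\nu$, and fix $t>0$. Since $\{0\}$ is closed, Proposition \ref{full} gives
\[
\limsup_{N\to\infty}\P(\tau_N\le tn)\le\P(X_t=0)=\P(\sigma/\nu\le t).
\]
In the other direction, let $\epsilon\in(0,1)$. By the Markov property, additivity and Lemma \ref{survT},
\[
\P\big(\tau_N>(t+\epsilon)n\big)\le\E\min\Big(1,\frac{C|\xi^\T_{tn}|}{\epsilon n}\Big)\longrightarrow\E\min\Big(1,\frac{CX_t}\epsilon\Big)\le\P(\sigma/\nu>t).
\]
Together these bounds prove convergence in distribution.

Since $\sigma<\infty$ almost surely, there is $C$ with $\P(\tau_N>Cn)\le1/2$ for all $N$. By monotonicity the same bound holds from every initial set. The Markov property at times $Cn,2Cn,\dots$ gives the tail estimate.
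\end{proof}

The convergence of moments follows, and \eqref{meansigma} with $\alpha=0$ gives the formula for $\E\tau_N$ at $\lambda_c$. This completes the proof of Theorem \ref{main}.

\begin{remark}\label{box}
Consider instead the critical process restricted to the box $\{1,\dots,r\}^d$, without periodic boundary. By Lemma \ref{twopoint}, a site has on average at most $CM^{-d/2}$ descendants in the box after a time $Mr^2$, and this is at most $1/2$ for a large constant $M$. The expected number of infectious sites at time $jMr^2$ is therefore at most $N2^{-j}$. So, with probability tending to $1$, the epidemic in the box ends within time $O(r^2\log N)$, which is $o(\sqrt N)$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BDF} A. Basak, R. Durrett and E. Foxall. Diffusion limit for the partner model at the critical value. \emph{Electron. J. Probab.} 23, 2018.

\bibitem{BG90} C. Bezuidenhout and G. Grimmett. The critical contact process dies out. \emph{Ann. Probab.} 18:1462--1482, 1990.

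\bibitem{BG91} C. Bezuidenhout and G. Grimmett. Exponential decay for subcritical contact and percolation processes. \emph{Ann. Probab.} 19:984--1009, 1991.

\bibitem{CD} G. Choquet and J. Deny. Sur l'\'equation de convolution $\mu=\mu*\sigma$. \emph{C. R. Acad. Sci. Paris} 250, 1960.

\bibitem{DSS} C. R. Doering, K. V. Sargsyan and L. M. Sander. Extinction times for birth-death processes: exact results, continuum asymptotics, and the failure of the Fokker--Planck approximation. \emph{Multiscale Model. Simul.} 3, 2005.

\bibitem{DoL} R. G. Dolgoarshinnykh and S. P. Lalley. Critical scaling for the SIS stochastic epidemic. \emph{J. Appl. Probab.} 43, 2006.

\bibitem{DL} R. Durrett and X.-F. Liu. The contact process on a finite set. \emph{Ann. Probab.} 16:1158--1173, 1988.

\bibitem{DST} R. Durrett, R. H. Schonmann and N. I. Tanaka. The contact process on a finite set. III: The critical case. \emph{Ann. Probab.} 17:1303--1321, 1989.

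\bibitem{EK} S. N. Ethier and T. G. Kurtz. \emph{Markov Processes: Characterization and Convergence}. Wiley, 1986.

\bibitem{Fox} E. Foxall. Critical behaviour of the partner model. arXiv:1412.3351, 2014.

\bibitem{FED} E. Foxall, R. Edwards and P. van den Driessche. Social contact processes and the partner model. \emph{Ann. Appl. Probab.} 26:1297--1328, 2016.

\bibitem{HH} M. Heydenreich and R. van der Hofstad. Random graph asymptotics on high-dimensional tori. \emph{Comm. Math. Phys.} 270, 2007. Part II: \emph{Probab. Theory Related Fields} 149, 2011.

\bibitem{HoHo} R. van der Hofstad and M. Holmes. The survival probability and $r$-point functions in high dimensions. \emph{Ann. of Math.} 178, 2013.

\bibitem{HS} R. van der Hofstad and A. Sakai. Gaussian scaling for the critical spread-out contact process above the upper critical dimension. \emph{Electron. J. Probab.} 9, 2004.

\bibitem{JSS} H. K. Janssen, B. Schaub and B. Schmittmann. Finite size scaling for directed percolation and related stochastic evolution processes. \emph{Z. Phys. B} 71, 1988.

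\bibitem{KN} G. Kozma and A. Nachmias. The Alexander--Orbach conjecture holds in high dimensions. \emph{Invent. Math.} 178, 2009.

\bibitem{Lam} A. Lambert. The branching process with logistic growth. \emph{Ann. Appl. Probab.} 15, 2005.

\bibitem{Lig} T. M. Liggett. \emph{Stochastic Interacting Systems: Contact, Voter and Exclusion Processes}. Springer, 1999.

\bibitem{LJ} S. L\"ubeck and H. K. Janssen. Finite-size scaling of directed percolation above the upper critical dimension. \emph{Phys. Rev. E} 72, 2005.

\bibitem{MV} J.-C. Mourrat and D. Valesin. Phase transition of the contact process on random regular graphs. \emph{Electron. J. Probab.} 21, 2016.

\bibitem{Sak} A. Sakai. Mean-field critical behavior for the contact process. \emph{J. Stat. Phys.} 104:111--143, 2001.

\bibitem{Swa} J. M. Swart. The contact process seen from a typical infected site. \emph{J. Theoret. Probab.} 22, 2009.

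\end{thebibliography}

\end{document}
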